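\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\IC}{IC}
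\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\mH}{H}
\DeclareMathOperator*{\Res}{Res}

\title[GV invariants in degrees two and three]
{Gopakumar--Vafa invariants of local curves in degrees two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the total space of a rank two bundle $N$ with canonical determinant on a curve $C$ of genus $g\geq2$. For general $N$ we give a closed formula for all the degree three Gopakumar--Vafa (GV) invariants of $X$. They agree with the prediction of local Gromov--Witten theory if $g=2$. For every $g\geq3$ they differ from it by an explicit non-zero residue, which counts cyclic triple covers of $C$ inside $X$. In degree two we remove the genericity hypothesis, and express the GV invariants of every local curve through the Euler characteristics of the Quot schemes of $N$.
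\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and results}
All varieties are defined over $\bC$. Fix a smooth projective curve $C$ of genus $g\geq2$ and put $\gamma=g-1$. If $N$ is a rank two bundle on $C$ with $\det N\cong\omega_C$, then $X=\Tot_C(N)$ is a Calabi--Yau (CY) $3$-fold, called a \emph{local curve}. It is the linear model for a neighbourhood of a curve in a CY $3$-fold, and the basic question about it is how multiples of $C$ should be counted.

There are two answers. Maulik and Toda \cite{MT} use sheaves to define integers $n_{h,r}(X)$, the \emph{Gopakumar--Vafa (GV) invariants} of genus $h$ and class $r[C]$. Bryan and Pandharipande \cite{BP08} define a local Gromov--Witten (GW) partition function $Z^{\GW}(\lambda,t)$ by localising with respect to the scaling of $N$. It depends only on $g$. Put
\[
q=-e^{i\lambda},\qquad u_k=\bigl(2\sin(k\lambda/2)\bigr)^2,\qquad u=u_1=q+2+q^{-1}.
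\]
The \emph{BPS numbers} of a series $Z$ are the numbers $n_{h,r}$ defined by
\begin{equation}\label{eq:BPS}
Z=\exp\Bigl(\sum_{r,k\geq1}\sum_h \frac{n_{h,r}}{k}\,u_k^{h-1}t^{kr}\Bigr).
\end{equation}
Let $n^{\GW}_{h,r}\in\bQ$ be those of $Z^{\GW}$. The \emph{GV/GW correspondence} in degree $r$ is the assertion that $n_{h,r}(X)=n_{h,r}^{\GW}$ for all $h$.

For general $N$ and $r=2$, Davison and Koseki \cite{DK} proved the correspondence when $g=2$, and for extremal $h$ when $g>2$. Xing \cite{Xing} then proved it for all $g$ and $h$. In these cases the zero section is the only compact curve involved. This stops being true in degree three, which is the main subject of this paper. Define rational functions
\begin{equation}\label{eq:HPhi}
\begin{gathered}
\Delta(z)=1+\frac{uz}{(1-z)^2},\qquad
H(v)=\frac{3v^3}{1-v^3}-\frac{v^2\Delta'(v^2)}{\Delta(v^2)},\\
\Phi(v)=v^{-2}(1-v^3)^2\,\Delta(v^2)^2\,H'(v),
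\end{gathered}
\end{equation}
and let $x_1,x_2,x_3$ be the roots of
\begin{equation}\label{eq:cubic}
x^3-(u^2+50u+81)x^2+\tfrac43(243-54u-u^2)\bigl((6-u)x-(4-u)(3-u)^2\bigr).
\end{equation}

\begin{thm}\label{thm:three}
Let $C$ be any curve of genus $g\geq2$, and let $N$ be a general stable bundle with determinant $\omega_C$. Then
\begin{equation}\label{eq:three}
\sum_h n_{h,3}(X)u^{h-1}=\sum_h n^{\GW}_{h,3}u^{h-1}
+u^{3\gamma}\Res_{v=0}\Phi^{\gamma}\,\frac{2\,dH}{3+2H},
\end{equation}
where
\begin{equation}\label{eq:GWthree}
\begin{aligned}
\sum_h n^{\GW}_{h,3}u^{h-1}={}&u^{3\gamma}\Bigl(x_1^\gamma+x_2^\gamma+x_3^\gamma
-(4-2\sqrt u)^\gamma-(4+2\sqrt u)^\gamma+\tfrac13\Bigr)\\
&-\tfrac13u^\gamma(3-u)^{2\gamma}.
\end{aligned}
\end{equation}
\end{thm}

\begin{cor}\label{cor:fail}
For general $N$, the GV/GW correspondence holds in degree three if and only if $g=2$. For every $g$ it holds in the range $h\leq3g$, and
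\[
n_{3g+1,3}(X)=n^{\GW}_{3g+1,3}-\frac{16}{3}\,9^{g-3}\binom g3 .
\]
\end{cor}

The non-zero invariants $n_{h,3}(X)$ for $g=2,3$ are as follows.
\begin{center}
\begin{tabular}{|c|cccccccccc|}
\hline
$h$&2&3&4&5&6&7&8&9&10&11\\ \hline
$g=2$&$-3$&2&73&50&1&&&&&\\
$g=3$&&$-27$&36&$-18$&4&2641&9604&2534&92&1\\ \hline
\end{tabular}
\end{center}
For $g=3$ the only discrepancy is $n_{10,3}^{\GW}=292/3$. For $g=4$ all the $n^{\GW}_{h,3}$ are integers, but $n_{13,3}(X)=n^{\GW}_{13,3}-192$.

In degree two we can treat every bundle. Let $\Quot_d(N)$ be the Quot scheme of rank one subsheaves of $N$ of degree $d$, and put $\varepsilon=(-1)^{h^0(N)}$.

\begin{thm}\label{thm:two}
For every rank two bundle $N$ with determinant $\omega_C$,
\[
\sum_h n_{h,2}(X)u^{h-1}=(-1)^\gamma\varepsilon\,u^{2\gamma}\sum_d\chi(\Quot_d(N))\,q^{-d}
-\frac{u^{2\gamma}}2-\frac{\varepsilon\,u^\gamma(4-u)^\gamma}2 .
\]
\end{thm}

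The low genus part of \cite[Theorem 1.3]{DK} also extends to every bundle and every prime degree.

\begin{thm}\label{thm:low}
Let $r$ be prime and let $N$ be arbitrary. For $h\leq r\gamma$ we have $n_{h,r}(X)=\varepsilon\,n^{\GW}_{h,r}$, and this number is the coefficient of $u^{h-1}$ in $-\varepsilon u_r^\gamma/r$.
\end{thm}

Finally, a non-linear deformation of $X$ makes the cycle $3C$ isolated without changing the normal bundle of $C$. In Theorem \ref{thm:isolated} we compute the contribution of this isolated triple curve. For $g=3$ and $h=10$ it is $100$, so it differs from both of the answers above.

\subsection{Strategy of the proofs}
As in \cite{DK}, we choose a quotient $N\to L$ of large degree. The extension class of $N$ is a linear function $f$ on the $L$-twisted Hitchin base $B$. The Hitchin fibration defines a constructible function $\sF$ on $B$, and the GV invariants are the value at the origin of its vanishing cycles $\phi_f\sF$. Theorem \ref{thm:three} is proved in three steps.
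\begin{enumerate}
\item We identify the characteristic cycle of $\sF$ with the virtual class of stable pairs in a family of CY $3$-folds. As a result, the GW invariants are an equivariant integral of $\phi_f\sF$. The difference between the two theories is then an integral over the projectivised support of $\phi_f\sF$.
\item For general $N$, this support consists of cyclic triple covers of $C$ lying in line subbundles of $N$. We show that the value of $\phi_f\sF$ at such a cover is, up to sign, the generating series of its Hilbert schemes of points.
\item We integrate over all the covers by intersection theory on Quot schemes and symmetric products. The result sums to one residue.
\end{enumerate}

\begin{rmk}
We do not obtain a closed formula for $r\geq4$. Step (1) is proved for prime $r$ only. Step (2) is special to $r=3$, since non-cyclic covers occur in higher degree.
\end{rmk}

\subsection{Relation to previous work}
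The closest results are those of \cite{DK,Xing} recalled above. Xing also found the sign $\varepsilon$ in $n_{g,2}(X)$ for special $N$, and showed by example that other degree two invariants can jump. Theorem \ref{thm:two} describes all such jumps.

Bryan and Pandharipande \cite{BP06} used cyclic triple covers to show that a curve of genus three is never $3$-rigid. They observed that integrality of $n^{\GW}_{h,3}$ breaks down in the genus of these covers. Theorem \ref{thm:three} gives the exact contribution of the covers for every $g$.

Step (1), which we use as a tool, is a case of the local GV/stable pairs conjecture of \cite{MT}. For local surfaces that conjecture is proved for irreducible cycles in \cite{MT}, and for del Pezzo surfaces by Zhao \cite{Zhao}. Our argument borrows from Pardon \cite{Par} the idea of comparing two theories at the general points of a large family, and from Migliorini--Shende \cite{MS18} the use of characteristic cycles and Severi strata. The comparison of weighted Euler characteristics with localised virtual classes was studied for shifted cotangent bundles in \cite{JT}. The summation in step (3) follows the pattern of \cite{MO}.

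\subsection{Plan of the paper}
Section \ref{sec:pre} fixes notation and states the known results that we need. Section \ref{sec:prime} carries out step (1) and proves Theorem \ref{thm:low}. Sections \ref{sec:two} and \ref{sec:three} treat degrees two and three. Appendix \ref{sec:GW} extracts \eqref{eq:GWthree} from \cite{BP08}.

\section{Preliminaries}\label{sec:pre}

\subsection{Constructible functions}
Let $\sG$ be a constructible function on a complex manifold $U$. Functions with values in $\bQ((q))$ are treated coefficient by coefficient. For a holomorphic function $W$ put
\[
\phi_W\sG(x)=\sG(x)-\int_{\mathrm{MF}_x}\sG\,d\chi,
\]
where $\mathrm{MF}_x$ is the Milnor fibre of $W-W(x)$ at $x$. We normalise characteristic cycles by $\CC((-1)^{\dim Y}\one_Y)=[T^*_YU]$ for closed submanifolds $Y$. We use the following facts.
\begin{itemize}
\item[(C1)] The operation $\phi$ commutes with proper pushforward and satisfies the Thom--Sebastiani formula \cite{KS,MasTS}.
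\item[(C2)] If $p\colon U\to U'$ is proper, then $\CC(p_*\sG)$ is obtained by refined pullback of $\CC(\sG)$ to $U\times_{U'}T^*U'$, followed by pushforward to $T^*U'$ \cite[Proposition 9.4.2]{KS}.
\item[(C3)] The cycle $\CC(\phi_W\sG)$ is the specialisation of $\CC(\sG)$ to the normal bundle of the graph of $dW$, which is identified with $T^*U$ \cite{Mas}. In particular $\phi_W\sG(x)$ depends only on $\CC(\sG)$ near $(x,dW_x)$.
\item[(C4)] If $U$ is a vector space and $(x,\xi)$ is a general point of a component of $\CC(\sG)$, then $\phi_\xi\sG(x)\neq0$.
\item[(C5)] If $W=\sum v_i\sigma_i$, where the $v_i$ and $\sigma_i$ are part of a coordinate system at $x$ and $\sG$ does not depend on the $\sigma_i$, then $\phi_W\sG(x)=\sG(x)$.
\end{itemize}
For (C4), the component is smooth near $(x,\xi)$ and its projection to $U^\vee$ has constant rank. By (C3), $\phi_\xi\sG(x)$ is then its multiplicity up to sign. For (C5), forget the $\sigma_i$. This maps the Milnor fibre, with contractible fibres, onto the complement of a thin tube around $\{v=0\}$ in a small ball. Every complex constructible function has Euler integral zero over that set.

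\subsection{Hitchin fibrations and GV invariants}
Fix $r\geq2$ and a line bundle $L$ of large degree $\ell$. Let $S=\Tot_C(L)$, with tautological coordinate $y$. Its canonical bundle $K_S$ is the pullback of $\omega_CL^{-1}$, so it has very negative degree on every compact curve in $S$. Put
\[
B=\bigoplus_{k=1}^r\mH^0(L^k),\qquad \Xi=B^\vee=\bigoplus_{k=1}^r\mH^1(\omega_CL^{-k}).
\]
To a compact divisor in $S$ of degree $e\leq r$ over $C$, with roots $y_1,\dots,y_e$, we attach the point $\beta=(\beta_k)\in B$ with $\beta_k=\frac1k\sum_i y_i^k$. This identifies such divisors with a smooth closed subvariety $B_e\subset B$, and turns sums of divisors into sums of vectors. We have $B_r=B$ and $B_1\cong\mH^0(L)$. We write $C_b$ for the divisor given by $b$.

Let $M$ be the moduli space of stable $L$-twisted Higgs bundles of rank $r$ and degree one, viewed as sheaves on $S$. It is smooth, and the Hitchin map $\beta\colon M\to B$ is projective. Define
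\[
\sF(b)=u^{-1}\sum_i\chi\bigl({}^p\mathcal H^i(\mathbf R\beta_*\IC_M)_b\bigr)q^i\in u^{-1}\mathbb Z[u].
\]
Write $N$ as an extension $0\to\omega_CL^{-1}\to N\to L\to0$, with class $f\in\mH^0(L^2)^\vee\subset\Xi$. By \cite{KM,KK}, as recalled in \cite[Section 2]{DK}, the series $\sum_hn_{h,r}(X)u^{h-1}$ is the Euler integral of $\phi_f\sF$. This function is invariant under the $\bC^*$-action with weight $k$ on $\mH^0(L^k)$. Hence
\begin{equation}\label{eq:GV}
\sum_h n_{h,r}(X)u^{h-1}=\phi_f\sF(0).
\end{equation}

For a compact curve $\Gamma$ put
\[
\sH(\Gamma)=\sum_{k\geq0}(-1)^k\chi(\Hilb^k\Gamma)\,q^{k+\chi(\mcO_\Gamma)}.
\]
Over the locus of integral curves the relative Hilbert schemes are smooth (see Lemma \ref{lem:reduced}). The Macdonald formula of \cite{MY,MS13} therefore gives
\begin{equation}\label{eq:Mac}
\sF(b)=(-1)^{\dim B}\,\sH(C_b)\qquad\text{if $C_b$ is integral.}
\end{equation}

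Let $rB_1\subset B$ be the locus of $r$-fold sections, and put $\sI=(-1)^{\dim B_1}\one_{rB_1}$. The quadratic form $c\mapsto f(c^2)$ on $\mH^0(L)$ has radical $\mH^0(N)$, so
\begin{equation}\label{eq:sign}
\phi_f\sI(0)=\varepsilon .
\end{equation}

\subsection{Stable pairs}
Let $P_n(X,e)$ be the space of stable pairs $\mcO_X\to F$ with $[F]=e[C]$ and $\chi(F)=n$. Let $\nu$ be its Behrend function \cite{Beh}, and put $Z^{\PT}(X)=\sum_{n,e}\chi(P_n(X,e),\nu)q^nt^e$.

\begin{thm}\label{thm:known}
Let $N=L_1\oplus L_2$ and $\delta=\deg L_1-\gamma$.
\begin{enumerate}
\item The stable pair series of $X$ defined by localisation for the scaling of $N$ equals $Z^{\GW}$.
\item Writing $c(\mu)$ for the sum of the contents of a partition $\mu$, and $\mathrm{hk}$ for hook length,
\[
Z^{\PT}(X)=\sum_\mu\bigl((-1)^\delta t\bigr)^{|\mu|}(-q)^{\delta c(\mu)}\prod_{\square\in\mu}u_{\mathrm{hk}(\square)}^{\gamma}.
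\]
\item If $N=\omega_C\oplus\mcO_C$, then the $n_{h,r}(X)$ are the BPS numbers of $Z^{\PT}(X)$.
\end{enumerate}
\end{thm}

Part (1) is the correspondence of \cite{BP08,OP}; see \cite[Section 5]{MPT} for the passage to pairs. The series in (2) is the one obtained by localisation for the torus which preserves the CY form \cite[Corollary 7.2]{BP08}. For that torus, localisation computes weighted Euler characteristics; see \cite{LQ} and \cite[Proposition 3.7]{BrPi}. Part (3) follows from the P=W theorem \cite{MaSh,HMMS} and the formula of \cite{HRV} for $E$-polynomials of character varieties, as observed in \cite{CDP}; see also \cite[Section 1.3]{DK}.

\section{Prime degree}\label{sec:prime}

\subsection{A family of CY $3$-folds}
We embed $\Xi$ in $\mH^1(S,K_S)$ by $\xi\mapsto\sum_k\xi_ky^{k-1}$. Let $X_\xi\to S$ be the $K_S$-torsor with class $\xi$, as in \cite{KM}. It is a CY $3$-fold, and $X_f=\Tot_C(N)$.

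Let $G$ be a pure one-dimensional sheaf on $S$ with compact support, and let $v\in\Ext^1(G,G)$. The trace of $v$ is the polar part of the logarithmic derivative of the characteristic polynomial $\prod(y-y_i)$ of $G$. Taking residues against $y^{k-1}dy$, we find that the Serre pairing satisfies
\begin{equation}\label{eq:pairing}
\langle \mathrm{id}_G\otimes\xi,v\rangle=\pm\langle\xi,d\beta(v)\rangle .
\end{equation}
Here and below $\pm$ is a universal sign which plays no role.

Extend $K_S$ over the ruled surface $\bP(L\oplus\mcO_C)$, with enough poles at infinity for the classes in $\Xi$ to extend. Projective closure then compactifies the $X_\xi$ in a smooth projective family. Over $S$, the divisor at infinity has normal bundle $K_S^{-1}$. It therefore has positive degree on every compact curve over $S$ which meets it. So compact cycles of degree $e$ cannot leave $X_\xi$ while their images stay in $S$. It follows that the relative Chow variety and the relative spaces of stable pairs $\mcP_{n,e}$ are projective over $B\times\Xi=T^*B$.

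An integral curve in $S$ with normalisation $\widetilde C$ lifts to $X_\xi$ if and only if $\xi$ vanishes in $\mH^1(\widetilde C,K_S)$. By the trace map this holds as soon as a finite cover of $\widetilde C$ lifts. Lifts are unique because $K_S$ is negative. So for $e\leq r$ the relative Chow variety in degree $e$ maps homeomorphically onto a closed conic subset $\Lambda_e\subset T^*B$.

\begin{lem}\label{lem:lifts}
We have $\dim\Lambda_e\leq\dim B$. At a general point of a component of dimension $\dim B$, the irreducible components of the cycle in $X_\xi$ are pairwise disjoint, and each has nodal image in $S$.
\end{lem}

\begin{proof}
Write $C_b=\sum m_iC_i$. Stratify $B_e$ by the multiplicities, degrees and geometric genera of the $C_i$. Put
\[
v_i=h^1(\widetilde C_i,K_S)=h^0(\omega_{\widetilde C_i}\otimes K_S^{-1}).
\]
At a general member, the tangent space of an equigeneric family containing $C_i$ injects into the sections of the normal sheaf of $\widetilde C_i\to S$ modulo torsion \cite[Chapter XXI, \S9]{ACG}. So the family has dimension at most $v_i$. The bundle $\omega_{\widetilde C_i}\otimes K_S^{-1}$ separates subschemes of length three. Hence in the case of equality the general member is immersed, with no triple points or tangent branches, that is, it is nodal.

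The restriction $\Xi\to\mH^1(C_b,K_S)=\bigoplus_{k\leq e}\mH^1(\omega_CL^{-k})$ is onto. Hence so is $\Xi\to\bigoplus_i\mH^1(\widetilde C_i,K_S)$. The fibre of $\Lambda_e$ over $b$ is the kernel of this map, which has codimension $\sum v_i$. This gives the bound on $\dim\Lambda_e$.

Suppose that the lifts of $\widetilde C_i$ and $\widetilde C_j$ meet at points $x$ and $x'$. For fixed $b$ there are finitely many possible pairs $(x,x')$. Then $\xi$ vanishes on the curve obtained from $\coprod\widetilde C_k$ by gluing $x$ to $x'$. On that curve $h^1(K_S)=\sum v_i+1$, and restriction from $\Xi$ is still onto. So this does not happen for general $\xi$ in the fibre.
\end{proof}

\subsection{Stable pairs and characteristic cycles}
By \cite{HT}, $\mcP_{n,e}$ has a perfect obstruction theory relative to $\Xi$. On the fibre $P=P_n(X_\xi,e)$ it is symmetric, so the obstruction sheaf is $\Omega_P$.

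\begin{lem}\label{lem:KS}
At a closed point of $P$, the obstruction to extending the pair in the direction $\eta\in\Xi$ is the covector $\pm d\langle\eta,\beta\rangle$.
\end{lem}

\begin{proof}
For a perfect complex $E$ on the compactification of $X_\xi$, let $o_E\in\Ext^2(E,E)$ be the product of its Atiyah class with the Kodaira--Spencer class of $\eta$. It is natural in $E$. The obstruction for $I=[\mcO\to F]$ is $o_I$ \cite{HT}.

A tangent vector to $P$ is a morphism $w\colon I\to F$. If $\partial\colon F\to I[1]$ is the connecting map, then $w$ induces the deformations $\partial w$ of $I$ and $v=w\partial$ of $F$. Naturality and cyclicity of the trace give $\langle o_I,\partial w\rangle=\pm\langle o_F,v\rangle$.

Let $p\colon X_\xi\to S$ be the projection and put $G=p_*F$. On $X_\xi$ the Kodaira--Spencer class is $p^*\eta$, with values in the vertical tangent bundle $p^*K_S$. So $o_F$ is the product of $\eta$ with the relative Atiyah class of $F$, which comes from the sequence
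\[
0\to p^*(G\otimes K_S^{-1})\to p^*G\to F\to0.
\]
Duality for $p$ gives $\langle o_F,v\rangle=\pm\langle\mathrm{id}_G\otimes\eta,p_*v\rangle$. Now apply \eqref{eq:pairing}.
\end{proof}

For $e\leq r$ define a function on $B$, supported on $B_e$, by
\[
\sZ_e=\sum_n\beta_*\bigl(\nu_{P_n(X_0,e)}\bigr)q^n .
\]

\begin{prop}\label{prop:pairs}
The cycle $\CC(\sZ_e)$ is the pushforward of $\sum_n[\mcP_{n,e}]^{\vir}q^n$ to $T^*B$. For every $\xi\in\Xi$,
\[
\phi_\xi\sZ_e=\sum_n\beta_*\bigl(\nu_{P_n(X_\xi,e)}\bigr)q^n .
\]
\end{prop}

\begin{proof}
Write $\mcP=\mcP_{n,e}$, and let $P$ be its fibre over $\xi$. The pushforward of $[\mcP]^{\vir}$ is a class of dimension $\dim B$ on $\Lambda_e$. By Lemma \ref{lem:lifts} it is a well-defined conic cycle. We show that its specialisation to the normal bundle of $B\times\{\xi\}$ is $\CC(\beta_*\nu_P)$. For $\xi=0$ this is the first assertion, and the second then follows from (C3).

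Embed $\mcP$ in $U\times\Xi$, where $U=\bP^m\times B$. By \cite[Section 4]{Beh}, $\CC(\nu_P)$ is the cycle of the obstruction cone $\mathfrak c\subset\Omega_U|_P$ attached to the surjection $\Omega_U|_P\to\Omega_P$. Let $\mathcal K$ be the preimage of $\mathfrak c$ under $d\beta\colon P\times\Xi\to\Omega_U|_P$. By (C2), $\CC(\beta_*\nu_P)$ is the pushforward of $(d\beta)^![\mathfrak c]\in A_*(\mathcal K)$. The image of $\mathcal K$ in $T^*B$ is isotropic, and specialisation commutes with proper pushforward. So it suffices to show that $[\mcP]^{\vir}$ specialises to this class in $A_*(\mathcal K)$.

We may check this after pulling back to a vector bundle torsor over $\bP^m$ with affine total space (Jouanolou's trick), which does not change Chow groups. We keep the same notation. The obstruction theory is now given by a vector bundle $E$ on $\mcP$ and a surjection from $E^\vee$ to the conormal sheaf of $\mcP$. On an affine \'etale neighbourhood of $\mcP$, the bundle extends and the surjection lifts. Thus $\mcP$ is the zero scheme of a section $s$ of $E$, and $[\mcP]^{\vir}$ is the localised Euler class of $s$.

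Deform the ambient space to the normal cone of $P$, with parameter $\tau$. The section $s/\tau$ is regular on the deformation space. On the special fibre $C_{P/U}\times\Xi$ it is $(w,\eta)\mapsto w+\partial_\eta s$, where $C_{P/U}\subset E|_P$. Localised Euler classes commute with specialisation. So $[\mcP]^{\vir}$ specialises to the refined pullback of $[C_{P/U}]$ along $-\partial s\colon P\times\Xi\to E|_P$.

Both $C_{P/U}$ and $\mathfrak c$ are preimages of the same subcone of the obstruction sheaf $\Omega_P$ \cite[Section 2]{Beh}. We may therefore replace $E|_P$ by $\Omega_U|_P$, and $-\partial s$ by any map $a\colon P\times\Xi\to\Omega_U|_P$ inducing the same map to $\Omega_P$. By Lemma \ref{lem:KS}, $a$ and $\pm d\beta$ agree in the fibre of $\Omega_P$ at every closed point. Along the linear homotopy between them, the preimage of $\mathfrak c$ is therefore always the set $\mathcal K$. Hence the two refined pullbacks agree in $A_*(\mathcal K)$.
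\end{proof}

\begin{lem}\label{lem:reduced}
Over the locus of reduced curves in $B_e$, the relative Hilbert schemes of points are smooth, and $\sZ_e(b)=(-1)^{\dim B_e}\sH(C_b)$.
\end{lem}

\begin{proof}
A sheaf on $X_0=\Tot(K_S)$ is a sheaf $G$ on $S$ with a map $G\to G\otimes K_S$. If $G$ is pure of rank one on a reduced curve, then $\Hom(G,G\otimes K_S)=0$. So over the reduced locus all families of pairs lie in $S$. By \cite[Proposition B.8]{PT} they form the relative Hilbert schemes, and that of $k$ points has pure dimension $\dim B_e+k$. Scaling the fibres of $K_S$ acts trivially on this scheme, and with non-zero weight on its obstruction spaces. Hence it is smooth, and $\nu=(-1)^{\dim B_e+k}$.
\end{proof}

\subsection{Comparison with GV invariants}
Multiply functions on $B$ by additive convolution, and let $k_*$ be pushforward under multiplication by $k$. In analogy with \eqref{eq:BPS}, define $\sF_e^{\PT}$ for $e\leq r$ by
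\begin{equation}\label{eq:Log}
1+\sum_{e\leq r}\sZ_et^e\equiv\exp\Bigl(\sum_{e,k}\frac1k\,k_*\sF^{\PT}_e\big|_{-q\mapsto(-q)^k}\,t^{ke}\Bigr)\pmod{t^{r+1}}.
\end{equation}
Let $p_a$ be the arithmetic genus of the curves in $B$. Consider the locus of integral curves of geometric genus $h$, and let $\Sigma_h$ be the union of its components of codimension $p_a-h$. We write $T^*_{\Sigma_h}B$ for the closure of the conormal bundle of its smooth part.

\begin{prop}\label{prop:prime}
Let $r$ be prime. Then $\sF=\sF_r^{\PT}$, and there is $\mathsf m\in u^{-1}\mathbb Z[u]$ such that
\begin{equation}\label{eq:CC}
\CC(\sF)=\sum_hu^{h-1}[T^*_{\Sigma_h}B]+\mathsf m\,[T^*_{rB_1}B].
\end{equation}
In particular, for every $N$ the $n_{h,r}(X)$ are the degree $r$ BPS numbers of $Z^{\PT}(X)$.
\end{prop}

\begin{proof}
We claim that $\phi_\xi\sF(b)$ and $\phi_\xi\sF_r^{\PT}(b)$ vanish unless $C_b$ lifts to a connected cycle in $X_\xi$.

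If $\phi_\xi\sF(b)\neq0$, then $\xi\circ\beta$ has a critical point $G\in M$ over $b$. By \eqref{eq:pairing}, $\mathrm{id}_G\otimes\xi=0$ in $\Ext^1(G,G\otimes K_S)$. This class is the obstruction to writing $G$ as the pushforward of a sheaf on $X_\xi$. Since $G$ is indecomposable, such a sheaf has connected support.

By (C1), $\phi_\xi$ commutes with the operations in \eqref{eq:Log}. By Proposition \ref{prop:pairs}, $\phi_\xi\sF_r^{\PT}$ is thus obtained by the same formula from the weighted Euler characteristics of pairs on $X_\xi$ with given cycle. These are multiplicative for disjoint cycles, so their logarithm is supported on connected cycles. This proves the claim.

By (C4) and Lemma \ref{lem:lifts}, at a general point of a component of $\CC(\sF)$ or $\CC(\sF^{\PT}_r)$ the divisor $C_b$ is a multiple of an integral nodal curve. As $r$ is prime, either $C_b$ is integral or the component is $T^*_{rB_1}B$. On the open set of integral curves we have $\sF=\sZ_r=\sF_r^{\PT}$, by \eqref{eq:Mac} and Lemma \ref{lem:reduced}. Hence $\sF-\sF^{\PT}_r=c\,\sI$ for some $c\in\bQ((q))$. Apply $\phi_f$ for an extension class $f$ with middle term $\omega_C\oplus\mcO_C$. Then \eqref{eq:sign} and Theorem \ref{thm:known}(3) give $c=0$.

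By the dimension count in Lemma \ref{lem:lifts}, the other components are conormal to components of the $\Sigma_h$. At a general point of $\Sigma_h$ the curve has $p_a-h$ nodes. Their smoothing parameters $z_i$ are independent, because $\mH^1(\omega_{\widetilde C_b}\otimes K_S^{-1})=0$. Near this point \eqref{eq:Mac} reads
\[
\sF=(-1)^{\dim B}u^{p_a-1}\prod_i\bigl(1-u^{-1}\one_{\{z_i=0\}}\bigr).
\]
So the multiplicity is $u^{h-1}$.
\end{proof}

\subsection{Comparison with GW invariants}
The scaling of $X_0=\Tot_C(L\oplus\omega_CL^{-1})$ extends to the family $X_\xi$. It acts with weight $k$ on $\mH^0(L^k)$ and with weight $2-k$ on $\mH^0(L^k)^\vee$. For an invariant function $\sG$ on $B$, define by equivariant localisation
\[
\sE(\sG)=\int_B0^!\CC(\sG),
\]
where $0\colon B\to T^*B$ is the zero section. The same definition applies on any smooth $\bC^*$-variety $Y$ with compact fixed locus, if $T^*Y$ is twisted by the character of weight two. By (C2), $\sE$ commutes with equivariant proper pushforward. It is multiplicative for external products.

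\begin{prop}\label{prop:GW}
For prime $r$ and every $f\in\mH^0(L^2)^\vee$,
\[
\sum_hn^{\GW}_{h,r}u^{h-1}=\sE(\sF)=\sE(\phi_f\sF).
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:pairs}, $0^!\CC(\sZ_e)$ is the pushforward of the equivariant class $\sum_n[P_n(X_0,e)]^{\vir}q^n$. So $\sE(\sZ_e)$ is the coefficient of $t^e$ in $Z^{\GW}$, by Theorem \ref{thm:known}(1). Applying $\sE$ to \eqref{eq:Log} gives the first equality. The point $f$ is fixed by $\bC^*$, so the specialisation in (C3) is equivariant. It preserves the equivariant class of a cycle in $T^*B$, which gives the second equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
By Riemann--Hurwitz, $\Sigma_h$ is empty unless $h-1\geq r\gamma$. So \eqref{eq:CC} gives $\sF\equiv\mathsf m\,\sI$ modulo $u^{r\gamma}$. Both $B_1$ and its twisted dual have weight one, so $\sE(\sI)=1$. The first assertion now follows from \eqref{eq:GV}, \eqref{eq:sign} and Proposition \ref{prop:GW}.

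To find the value, take $\delta=0$ in Theorem \ref{thm:known}(2), so that $\varepsilon=1$. The coefficient of $t^r$ in $\log Z^{\PT}$ is divisible by $u^{r\gamma}$, and it equals $\sum_hn_{h,r}u^{h-1}+u_r^\gamma/r$.
\end{proof}

\section{Degree two}\label{sec:two}
Let $r=2$. Let $e_d$ be the Euler characteristic of the space of line subbundles of $N$ of degree $d$.

\begin{prop}\label{prop:two}
We have $\phi_f\sZ_2(0)=\varepsilon\,(uu_2)^\gamma\sum_de_d\,q^{\gamma-d}$.
\end{prop}

\begin{proof}
Fix $L$. For $f=0$, torus localisation shows that only $L$ and $\omega_CL^{-1}$ contribute to the $e_d$, and the formula is Theorem \ref{thm:known}(2). It therefore suffices to prove the formula up to $\varepsilon$ times a series independent of $f$.

By Lemma \ref{lem:reduced} and invariance under translation by $\mH^0(L)$, the function $\sZ_2$ differs from $b\mapsto(-1)^{\dim B}\sH(C_b)$ by a multiple of $\sI$. By \eqref{eq:sign} we may use the latter function. Translation splits off the factor $\mH^0(L)$ of $B$, and by (C1) this factor contributes $\varepsilon$. We are left with the curves $y^2=a$, for $a\in\mH^0(L^2)$.

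An ideal of finite colength on such a curve is uniquely of the form
\[
\mcO(-D')\cdot\bigl(\mcO(-D),\,y-c\bigr),\qquad c\in\mH^0(L|_D),\quad c^2=a|_D,
\]
with $D$ and $D'$ effective divisors on $C$. Its colength is $2\deg D'+\deg D$. The sum over $D'$ gives $(1-q^2)^{2\gamma}=(-q^2u_2)^\gamma$. We have $h^0(L^2)=2\ell-\gamma$ and $1-p_a=-2\gamma-\ell$. So our function on $\mH^0(L^2)$ is
\[
\sG(a)=u_2^\gamma\,q^{-\ell}\int_{\{(D,c)\,:\,c^2=a|_D\}}(-q)^{\deg D}\,d\chi .
\]

For a function $W$ on a variety $Y$ put $[Y,W]=\chi(W^{-1}(0))-\chi(W^{-1}(1))$. This vanishes for a non-constant affine function on a vector space. It equals $(-1)^{\rho}$ for a quadratic form of rank $\rho$. Since $\sG$ is invariant under scaling, $\phi_f\sG(0)=\int_{f=0}\sG\,d\chi-\int_{f=1}\sG\,d\chi$. For fixed $D$, introduce $\eta\in\mH^0(L^2|_D)^\vee$. Then
\begin{align*}
\bigl[\{(a,c):c^2=a|_D\},f(a)\bigr]
&=\bigl[\{(a,c,\eta)\},\,f(a)+\eta(c^2-a|_D)\bigr]\\
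&=\int_{\{\eta\,\mapsto f\}}(-1)^{\rho(\eta)}\,d\chi .
\end{align*}
The last integral is over those $\eta$ which restrict to $f$ on $\mH^0(L^2)$, and $\rho(\eta)$ is the rank of the form $\eta(c^2)$.

By Serre duality such an $\eta$ is the polar part of a unique meromorphic splitting of $N\to L$ with poles bounded by $D$. In other words it is a lift $L(-D)\to N$. The saturation of the lift is a subbundle $A\cong L(-D_0)$, where $D_0\leq D$ is the polar divisor. We have $\rho(\eta)=\deg D_0=\ell-\deg A$. Every line subbundle except $\omega_CL^{-1}$ arises in this way, and $D-D_0$ is arbitrary. The sum over $D-D_0$ gives $(1+q)^{2\gamma}=(qu)^\gamma$. Hence
\[
\phi_f\sG(0)=(uu_2)^\gamma\int_{\{A\neq\omega_CL^{-1}\}}q^{\gamma-\deg A}\,d\chi .
\]
The omitted term is independent of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By Lemma \ref{lem:reduced}, $\phi_f\sZ_1(0)=\varepsilon u^\gamma$. Proposition \ref{prop:prime} then gives
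\[
\sum_hn_{h,2}(X)u^{h-1}=\phi_f\sZ_2(0)-\tfrac12u^{2\gamma}-\tfrac12\varepsilon u_2^\gamma .
\]
Passing from a subsheaf to its saturation gives
\[
\sum_d\chi(\Quot_d(N))q^{-d}=(1-q)^{2\gamma}\sum_de_dq^{-d}.
\]
Now use Proposition \ref{prop:two} and $u_2=u(4-u)=-u(1-q)^2/q$.
\end{proof}

\section{Degree three}\label{sec:three}
Let $r=3$. Take $\ell$ so large that $L$ is a quotient of every stable $N$. Let $f$ be general, and put $\sG=\phi_f\sF$.

\subsection{Cyclic triple covers}

\begin{lem}\label{lem:general}
A general $N$ has the following properties.
\begin{enumerate}
\item $\mH^0(N)=0$.
\item For $d\geq0$, the scheme $\Quot_d(N)$ is empty or smooth of dimension $\gamma-2d$.
\item Let $m_1,\dots,m_n$ be positive integers with sum $3d$. The map $\Quot_d(N)\to\Pic^{3d}(C)$, $A\mapsto A^3$, is transverse to the map $C^n\to\Pic^{3d}(C)$, $(p_i)\mapsto\mcO(\sum m_ip_i)$.
\end{enumerate}
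\end{lem}

\begin{proof}
Property (1) is open, and holds for a general split bundle with summands of degree $\gamma$. Deformations of an injection $A\to N$, with $A$ and $\det N$ fixed, are governed by the complex $\mathcal End_0(N)\to\mathcal Hom(A,N)$. This map is generically surjective, so there are no obstructions. The universal Quot scheme is thus smooth over $\Pic^d(C)$, and its fibre products with the $C^n$ are smooth of the expected dimension. Only finitely many $d\geq0$ occur for stable $N$. Now apply generic smoothness over the moduli of $N$.
\end{proof}

\begin{lem}\label{lem:support}
The function $\sG$ is supported on $\mH^0(L^3)\subset B$. If $\sG(b)\neq0$ and $b\neq0$, then $C_b$ is the image of an integral curve
\[
\Gamma=\{w^3=s\}\subset\Tot_C(A)\subset X,
\]
for a unique line subbundle $A\subset N$ and section $s\in\mH^0(A^3)$. Here $b=j^3s$, where $j\colon A\to L$ is the induced map.
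\end{lem}

\begin{proof}
Intersect the support of $\CC(\sF)$ with $B\times\mH^0(L^2)^\vee$, and let $Y$ be a component which dominates $\mH^0(L^2)^\vee$. Since $\CC(\sF)$ is conic Lagrangian, the form $\langle f,d\beta_2\rangle$ vanishes on $Y$. The variety $Y$ is stable under $\bC^*$. Contracting with the generator of the action gives $\langle f,\beta_2\rangle=0$ on $Y$. Differentiating gives $\langle df,\beta_2\rangle=0$, so $\beta_2=0$ on $Y$ by dominance. As $f$ is general, $\beta_2$ vanishes on the support of $\sG$.

If $\sG(b)\neq0$, then $C_b$ lifts to a cycle $\Gamma$ in $X$. The fibrewise sum of $\Gamma$ is a section of $N$, so $\beta_1=0$. Thus $C_b=\{y^3=b\}$. By uniqueness of lifts, $\Gamma$ is invariant under $\mu_3\subset\bC^*$. For $b\neq0$ its general fibre over $C$ is a free $\mu_3$-orbit, which spans a line. These lines define $A$. The curve $\Gamma$ is integral because $N$ has no sections.
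\end{proof}

\subsection{Fibrewise GV invariants}

\begin{prop}\label{prop:fibre}
Let $A\subset N$ be a line subbundle of degree $d$, let $0\neq s\in\mH^0(A^3)$, and let $\Gamma=\{w^3=s\}$. Then $\sG(j^3s)=(-1)^d\,\sH(\Gamma)$.
\end{prop}

\begin{proof}
Put $b=j^3s$. By Propositions \ref{prop:pairs} and \ref{prop:prime}, $\sG(b)$ is the weighted count of the stable pairs on $X$ with cycle $\Gamma$. So we are free to change the quotient $N\to L$. Choose it of very large degree, such that the zeros of $j$ are simple and disjoint from those of $s$. The map $\Gamma\to C_b$ then normalises $\ell-d$ ordinary triple points, and is an isomorphism elsewhere.

\emph{Step 1: removing the triple points.}
Let $V\subset B$ be the germ at $b$ of those curves which still have three smooth branches near each triple point. These are the deformations of $\Gamma$ as a divisor in an immersed neighbourhood of it in $S$. They are unobstructed, and
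\[
T_bV=\mH^0(\omega_\Gamma\otimes K_S^{-1})=\mH^0(L)\oplus\mH^0(LA)\oplus\mH^0(LA^2).
\]
This space is embedded in $B$ by $(1,j,j^2)$. So $V$ is a submanifold of codimension $3(\ell-d)=p_a-p_a(\Gamma)$. Let $\sF_V$ be the function on $V$ with value $(-1)^{\dim V}\sH(\Gamma')$ at a deformation $\Gamma'$ of $\Gamma$.

Let $T$ be the product of the miniversal deformation spaces of the singularities of $\Gamma$. For large $\ell$ the map $V\to T$ is a submersion. Consider also an auxiliary spectral curve $y^3=ss'$, where $s'$ has many simple zeros away from those of $s$. It has the same singularities as $\Gamma$, and its Hitchin base also maps submersively to $T$. In both families, the function $\sH(\Gamma')u^{1-p_a(\Gamma')}$ and the $\delta$-invariant are pulled back from $T$. So \eqref{eq:Mac} and \eqref{eq:CC} for the auxiliary family imply that
\[
\CC(\sF_V)=\sum_hu^{h-1}[T^*_{V_h}V].
\]
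Here $V_h$ is the part of codimension $p_a(\Gamma)-h$ of the locus of geometric genus $h$ in $V$. It is the union of the local branches of $\overline{\Sigma}_h$ which lie in $V$, up to closure.

A point of $\Lambda_3$ close to $(b,f)$ gives a cycle close to $\Gamma$. Over a small disc around a zero of $j$, such a cycle consists of three disjoint sections, because $\Gamma$ does. So its image in $S$ belongs to $V$. By \eqref{eq:CC}, $\sF$ and the extension of $\sF_V$ by zero therefore have the same characteristic cycle near $(b,f)$. By (C3), $\sG(b)=\phi_f\sF_V(b)$.

Translation splits off a factor $\mH^0(L)$ of $V$. On it $f$ is a non-degenerate quadratic form, so it contributes $1$. We now replace $V$ by its part $\{\beta_1=0\}$, with the corresponding sign in $\sF_V$. Then $\dim V=2\ell+3d-2\gamma\equiv d\pmod2$, and we must show that $\phi_f\sF_V(b)=\sF_V(b)$.

\emph{Step 2: a normal form for $f$.}
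The group $\mu_3$ acts on $V$. The fixed locus $V_0$ has dimension $h^0(LA^2)=\ell+2d-\gamma$. It contains the smooth family of deformations $(A',j',s')$ of $(A,j,s)$, which has the same dimension, so the two coincide. The normal space to $V_0$ is $\mH^0(LA')$. Choose linearised normal coordinates $v_i$. They transform by the same non-trivial character as $f$. Hence $f$ vanishes on $V_0$, and
\[
f|_V=\sum_iv_i\sigma_i
\]
for some functions $\sigma_i$.

On $V_0$, the vector $\sigma=(\sigma_i)$ is the functional $f(j'\,\cdot\,)\in\mH^0(LA')^\vee$. This is the obstruction to lifting $j'$ to $N$, and a lift is unique if it exists. So the zero scheme $R$ of $\sigma$ in $V_0$ parametrises pairs $(A'\subset N,s')$. By Lemma \ref{lem:general} it is smooth of dimension $d=\dim V_0-h^0(LA)$. Hence the $d\sigma_i$ are independent on $V_0$.

A zero of $s$ of order $m$ contributes to $T$ the deformations of $w^3=x^m$ by the monomials $x^i$ and $x^iw$, for $i\leq m-2$. Accordingly $T=T_0\times T_1$, where $T_0$ is the $\mu_3$-fixed part. We may choose the submersion $V\to T$ to be equivariant, and include the coordinates of $T_1$ among the $v_i$. A tangent vector to $\Sym^{3d}C$ at $\operatorname{div}(s)=\sum m_ip_i$ maps to zero in $T_0$ exactly when it comes from moving the points $p_i$. So Lemma \ref{lem:general}(3) shows that $R\to T_0$ is a submersion.

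It follows that the $v_i$, the $\sigma_i$ and the coordinates of $T_0$ are part of a coordinate system on $V$. The function $\sF_V$ is pulled back from $T$, so it does not depend on the $\sigma_i$. Now (C5) applies.
\end{proof}

\begin{lem}\label{lem:local}
Define $\alpha_m$ by $\sum_{m\geq0}\alpha_mz^m=1/\bigl((1-z^3)\Delta(z)\bigr)$. If $\operatorname{div}(s)=\sum m_ip_i$, then
\[
(-1)^d\,\sH(\Gamma)=u^{3\gamma}\prod_i\alpha_{m_i}.
\]
\end{lem}

\begin{proof}
Put $Q=-q$. Let $h_m(Q)$ be the generating series of the Euler characteristics of the punctual Hilbert schemes of $w^3=x^m$. Since $\chi(\mcO_\Gamma)=-3\gamma-3d$, the product formula holds with $Q^{-m}(1-Q)^3h_m$ in place of $\alpha_m$.

By the formula conjectured in \cite{OS} and proved in \cite{Mau}, $Q^{1-m}(1-Q)h_m$ is the coefficient of $a^{2m-2}$ in the HOMFLY polynomial of the closure of the $3$-strand braid $(\sigma_1\sigma_2)^m$. It is therefore the value of a fixed trace on the Hecke algebra in which the $\sigma_i$ have eigenvalues $Q^{-1/2}$ and $-Q^{1/2}$. The three irreducible characters take the values $Q^{-m}$, $Q^m$ and $\omega^m+\omega^{-m}$ on this braid, where $\omega=e^{2\pi i/3}$.

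For $m$ prime to $3$, the torus-fixed ideals are $(x^{i_0},x^{i_1}w,x^{i_2}w^2)$ with $i_2\leq i_1\leq i_0\leq i_2+m$. Counting them gives
\[
h_m=\frac{(1-Q^{m+1})(1-Q^{m+2})}{(1-Q)(1-Q^2)(1-Q^3)}.
\]
This determines the coefficients of the three characters. So for all $m\geq1$,
\[
Q^{-m}(1-Q)^3h_m=\frac{Q^{-m}+Q^{m+3}+(Q+Q^2)(\omega^m+\omega^{-m})}{(1+Q)(1+Q+Q^2)} .
\]
The right hand side is $1$ for $m=0$. Summing it against $z^m$ gives
\[
\frac{(1-z)^2}{(1-z^3)(1-Qz)(1-Q^{-1}z)}=\frac1{(1-z^3)\Delta(z)}.\qedhere
\]
\end{proof}

\subsection{A Quot scheme calculation}
Away from the origin, $\sG$ descends to a function $\overline\sG$ on $\bP=\bP\mH^0(L^3)$. Let $c_*(\overline\sG)$ be its Chern--Schwartz--MacPherson class, and let $\zeta$ be the hyperplane class.

For $d\geq0$ put $R_d=\Quot_d(N)\times_{\Pic^{3d}(C)}\Sym^{3d}C$. It maps to $\bP$ by $(A,s)\mapsto[j^3s]$. Give the point with divisor $\sum m_ip_i$ the weight
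\begin{equation}\label{eq:weight}
\prod_i\,[z^{m_i}]\,\Delta(z)^{-1}.
\end{equation}
If $A$ is saturated, the points of $\coprod_dR_d$ with the same image as $(A,D)$ are the $(A(-D'),D-3D')$ with $0\leq3D'\leq D$. The sum over $D'$ supplies the factor $(1-z^3)^{-1}$ in Lemma \ref{lem:local}. Thus $u^{-3\gamma}\overline\sG$ is the pushforward of the weight \eqref{eq:weight} from $\coprod_dR_d$.

\begin{prop}\label{prop:residue}
For every power series $\vartheta$,
\[
\int_{\bP}\vartheta(\zeta)\cap c_*(\overline\sG)=u^{3\gamma}\Res_{v=0}\Phi^\gamma\,\vartheta(H)\,dH .
\]
\end{prop}

\begin{proof}
Divide by $u^{3\gamma}$. Through \eqref{eq:weight} and \eqref{eq:HPhi}, both sides make sense for an arbitrary series $\Delta$ with constant term one. They are polynomials in finitely many of its coefficients. So we may assume that $\Delta=\prod_{i=1}^n(1-c_iz)$. The weight \eqref{eq:weight} is then the sum over $k_1+\dots+k_n=3d$ of the pushforwards of the constant $\prod c_i^{k_i}$ from
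\[
R_{d,k}=\Quot_d(N)\times_{\Pic^{3d}(C)}\prod_i\Sym^{k_i}C .
\]
By Lemma \ref{lem:general}, $R_{d,k}$ is smooth of the expected dimension. We must sum the integrals $I_{d,k}=\int_{R_{d,k}}c(TR_{d,k})\,\vartheta(\zeta)$.

Let $J$ be the variety of line bundles $(A,M_1,\dots,M_n)$ of degrees $(d,k_1,\dots,k_n)$ with $A^3\cong\bigotimes M_i$. Normalise the Poincar\'e bundles at a point of $C$, and let $\theta_0,\dots,\theta_n$ be the theta classes of the factors. Then $R_{d,k}$ is the fibre product over $J$ of the projectivisations of the complexes $\mathbf R\Gamma(N\otimes A^{-1})$ and $\mathbf R\Gamma(M_i)$. Their Chern characters are $-2d-2\theta_0$ and $k_i-\gamma-\theta_i$. If $y_0,\dots,y_n$ are the relative hyperplane classes, then $\zeta=3y_0+y_1+\dots+y_n$.

For a complex with Chern character $e-\Theta$, the relative tangent bundle of the projectivisation has Chern class $(1+y)^e\exp(-\Theta/(1+y))$. Pushforward is the residue at $y=0$ against $y^{-e}\exp(\Theta/y)\,dy$. For $i\geq1$ put
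\[
\kappa_0=\frac2{y_0(1+y_0)},\qquad \kappa_i=\frac1{y_i(1+y_i)},\qquad
\Psi=\frac9{\kappa_0}+\sum_{i\geq1}\frac1{\kappa_i}.
\]
The theta classes enter through $\int_J\exp(\sum\kappa_i\theta_i)$. This integral is the $g$-th power of the determinant of the form $\sum\kappa_ia_i^2$ on the lattice $\{3a_0=a_1+\dots+a_n\}$. That determinant is $\Psi\prod_{i\geq0}\kappa_i$. With $\rho_i=y_i/(1+y_i)$ we obtain
\[
I_{d,k}=\Res_{y=0}\ \vartheta(\zeta)\,\rho_0^{2d}\prod_{i\geq1}\rho_i^{\gamma-k_i}\,
\Bigl(\Psi\prod_{i\geq0}\kappa_i\Bigr)^g\,dy_0\cdots dy_n .
\]
We have $\kappa_0dy_0=2\,d\rho_0/\rho_0$. For $i\geq1$ we have $\kappa_idy_i=d\rho_i/\rho_i$ and $\rho_i\kappa_i=(1-\rho_i)^2$. So $I_{d,k}$ is the coefficient of $\rho_0^{-2d}\prod\rho_i^{k_i}$ in
\begin{equation}\label{eq:integrand}
2\,\vartheta(\zeta)\,\Psi\,\Bigl(\kappa_0\Psi\prod_{i\geq1}(1-\rho_i)^2\Bigr)^\gamma .
\end{equation}

The expression \eqref{eq:integrand} is a Laurent series in $\rho_0$ and a power series in the other $\rho_i$. Substitute $\rho_0=v^3$ and $\rho_i=c_iv^2$. The monomials of degree zero in $v$ are exactly those above with $\sum k_i=3d$. So $\sum_{d,k}I_{d,k}\prod c_i^{k_i}$ is the constant term in $v$. Under the substitution
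\[
\zeta=H(v),\qquad 2\Psi=vH'(v),\qquad \kappa_0=2v^{-3}(1-v^3)^2 .
\]
Hence \eqref{eq:integrand} becomes $\vartheta(H)\,vH'\,\Phi^\gamma$, as required.
\end{proof}

\subsection{GV invariants for $\Tot(N)$}

\begin{proof}[Proof of Theorem \ref{thm:three}]
We claim that every $\bC^*$-invariant function $\sG$ supported on $\mH^0(L^3)$ satisfies
\begin{equation}\label{eq:defect}
\sG(0)-\sE(\sG)=\int_{\bP}\frac{2}{3+2\zeta}\cap c_*(\overline\sG).
\end{equation}
For $\one_{\{0\}}$ both sides vanish. By resolution of singularities, it remains to treat the pushforward of $\one_Y$, where $Y$ is the total space of $\mcO(-1)$ over a smooth projective variety $R\to\bP$. Then $\sG(0)=\chi(R)$.

Let $\hbar$ be the equivariant parameter. The number $\sE(\sG)$ is the integral over $Y$ of the Euler class of $TY$ twisted by the weight $-2\hbar$. The normal bundle of the fixed locus $R$ has Euler class $3\hbar-\zeta$. The integral is independent of $\hbar$, so we may put $\hbar=-1/2$. This gives
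\[
\sE(\sG)=\int_Rc(TR)\,\frac{1+2\zeta}{3+2\zeta}=\chi(R)-\int_R\frac{2\,c(TR)}{3+2\zeta},
\]
which proves \eqref{eq:defect}.

Now take $\sG=\phi_f\sF$. By \eqref{eq:GV} and Proposition \ref{prop:GW}, the left hand side of \eqref{eq:defect} is $\sum_h(n_{h,3}(X)-n^{\GW}_{h,3})u^{h-1}$. Proposition \ref{prop:residue} evaluates the right hand side and gives \eqref{eq:three}. Formula \eqref{eq:GWthree} is proved in Appendix \ref{sec:GW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fail}]
At a point of $R_d$ whose divisor has $n$ distinct points, the weight \eqref{eq:weight} is divisible by $u^n$. By Lemma \ref{lem:general} such points form a set of dimension $n-2d-1$, so $n\geq2d+1$. In particular $R_0$ is empty. If $g=2$, then $\Quot_d(N)$ is empty for $d\geq1$, so $\overline\sG=0$.

Let $g\geq3$. Modulo $u^4$ only $R_1$ contributes. It is a reduced finite set whose points have weight $-u^3$. The class of $\Quot_1(N)$ in $\Pic^1(C)$ is $(2\theta)^3/3!$, and that of $\Sym^3C$ in $\Pic^3(C)$ is $\theta^{g-3}/(g-3)!$. Pullback under $A\mapsto A^3$ multiplies $\theta$ by $9$. So $R_1$ has $8\cdot9^{g-3}\binom g3$ points, and each contributes $-\frac23u^{3\gamma+3}$ to \eqref{eq:defect}.
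\end{proof}

\subsection{An isolated triple curve}
Let $\xi=(0,f,f_3)\in\Xi$, with $(f,f_3)$ general. The zero section of $S$ lifts to a curve $C\subset X_\xi$ with normal bundle $N$. Let $m_h$ be the degree three BPS numbers of the stable pairs on $X_\xi$ supported on $C$.

\begin{thm}\label{thm:isolated}
The cycle $3C$ is an isolated point of the Chow variety of $X_\xi$, and
\[
\sum_hm_hu^{h-1}=\sum_hn_{h,3}(X)u^{h-1}-u^{3\gamma}\Res_{v=0}\Phi^\gamma\,\frac{dH}{1+H}.
\]
\end{thm}

\begin{proof}
The part of $\Lambda_3$ over $3B_1$ is $\Lambda'=T^*_{3B_1}B$. Let $\Lambda''$ be the closure of its complement. By Lemma \ref{lem:lifts}, $\Lambda''$ does not contain $\Lambda'$. Both sets are invariant under translation by $\mH^0(L)$, so $(0,\xi)\notin\Lambda''$ for general $(f,f_3)$. The function $\xi$ on $3B_1$ has a non-degenerate critical point at the origin. Hence $3C$ is isolated. By Propositions \ref{prop:pairs} and \ref{prop:prime}, $\sum m_hu^{h-1}=\phi_\xi\sF(0)$, and this is the multiplicity $\mathsf m$ in \eqref{eq:CC}.

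Under the specialisation in (C3) at $f$, the cycle $[\Lambda']$ becomes $[T_0^*B]$. No component of $\Lambda''$ contributes to $[T_0^*B]$. If one did, there would be points $(b_\tau,f+\tau\eta_\tau)\in\Lambda''$ with $\tau\to0$, $b_\tau\to0$ and $\eta_\tau\to\eta$ general. Acting by $\tau\in\bC^*$ and passing to the limit would give $(0,(0,f,\eta_3))\in\Lambda''$, a contradiction.

So $\mathsf m$ is the multiplicity of $T_0^*B$ in $\CC(\sG)$. This is $\sG(0)$ minus the Euler integral of $\overline\sG$ over the complement of a general hyperplane in $\bP$. That Euler integral equals $\int_\bP(1+\zeta)^{-1}\cap c_*(\overline\sG)$, and Proposition \ref{prop:residue} applies.
\end{proof}

\appendix
\section{The degree three Gromov--Witten series}\label{sec:GW}
Let $Z_r$ be the coefficient of $t^r$ in $Z^{\GW}$. By \cite[Section 8]{BP08},
\[
Z_1=u^\gamma,\qquad Z_2=u^{2\gamma}\bigl((4-2\sqrt u)^\gamma+(4+2\sqrt u)^\gamma\bigr).
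\]
Since $u_3=u(3-u)^2$, formula \eqref{eq:GWthree} is equivalent to the following.

\begin{prop}
We have $Z_3=u^{3\gamma}(x_1^\gamma+x_2^\gamma+x_3^\gamma)$.
\end{prop}

\begin{proof}
In \cite{BP08} the local theory is described as a semisimple TQFT. Its idempotents are the eigenvectors of an explicit operator $\mathsf M_2$, and its dependence on the degree of the bundle is given by the Calabi--Yau cap. We set the two equivariant parameters equal and rescale the basis. The description then reads as follows.

On symmetric functions of degree $r$, with the Hall inner product, put
\begin{gather*}
\mathsf M=\frac12\sum_{k,l}\Bigl((k+l)p_kp_l\frac{\partial}{\partial p_{k+l}}
+kl\,p_{k+l}\frac{\partial^2}{\partial p_k\partial p_l}\Bigr)
-\sum_kk^2\cot\Bigl(\frac{k\lambda}2\Bigr)p_k\frac{\partial}{\partial p_k},\\
\mathbf c=\sum_{|\mu|=r}\frac{p_\mu}{z_\mu\prod_i2\sin(\mu_i\lambda/2)} .
\end{gather*}
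Then $Z_r=\sum_{\mathbf x}\bigl(\langle\mathbf x,\mathbf x\rangle/\langle\mathbf x,\mathbf c\rangle^2\bigr)^\gamma$, where $\mathbf x$ runs over an eigenbasis of $\mathsf M$.

Let $r=3$ and $T=\tan(\lambda/2)$, so that $T^2=u/(4-u)$. We use the orthonormal basis $p_1^3/\sqrt6$, $p_1p_2/\sqrt2$, $p_3/\sqrt3$. Up to adding a scalar to $\mathsf M$,
\[
\mathsf M=\begin{pmatrix}0&\sqrt3&0\\ \sqrt3&2T&\sqrt6\\ 0&\sqrt6&6T\frac{4-u}{3-u}\end{pmatrix},
\qquad
\mathbf c=u^{-3/2}\Bigl(\frac1{\sqrt6},\ \frac T{\sqrt2},\ \frac{u}{\sqrt3\,(3-u)}\Bigr).
\]
Let $s$ be a root of $3(s-1)(s+2)^2+u(s+3)$, and put $m=3-2/((s+1)(s+2))$. Substitution shows that
\[
\mathbf x=\Bigl(\sqrt6,\ \sqrt2\,Tm,\ -2\sqrt3\,\frac{s^2+2s-1}{(s+1)^2}\Bigr)
\]
is an eigenvector with eigenvalue $Tm$, and that
\[
\langle\mathbf x,\mathbf x\rangle=\frac{24(s^2+4s+1)}{s(s+1)^4},\qquad
\langle\mathbf x,\mathbf c\rangle=\frac{2(s+3)}{u^{3/2}\,s(s+1)^3}.
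\]
Hence $\langle\mathbf x,\mathbf x\rangle/\langle\mathbf x,\mathbf c\rangle^2=u^3x$, where
\[
x=\frac{6s(s+1)^2(s^2+4s+1)}{(s+3)^2}.
\]
The three roots $s$ give an eigenbasis. Eliminating $s$ shows that the three values of $x$ are the roots of \eqref{eq:cubic}.
\end{proof}

\end{document}
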